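\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\res}{\operatorname{res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\cm}{{\mathcal M}}
\newcommand{\cn}{{\mathcal N}}
\newcommand{\co}{{\mathcal O}}
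\newcommand{\cp}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ct}{{\mathcal T}}

\begin{document}
\title[Singularities of generalized quiver varieties]{Singularities of generalized quiver varieties and orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the strata of Scherotzke's generalized quiver varieties of Dynkin type, with no hypothesis on the quantum Cartan matrix or on the characteristic. We determine the non-empty strata and their closure order, and we relate this order to the Jensen--Su--Zimmermann order. We prove that the closure of every stratum is irreducible, normal and Cohen--Macaulay, and has a rational resolution. The same holds for the graded quiver varieties of any acyclic quiver. It follows that all orbit closures of representations of Dynkin quivers, including type $E$, have these properties. Furthermore, we prove the conjecture that their ideals are generated by rank conditions.
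\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Generalized quiver varieties were introduced by Scherotzke in \cite{Sch}. They depend on a quiver $Q$ and an automorphism $F$ of its repetition quiver. The powers of the translation $\tau$ give Nakajima's classical and cyclic quiver varieties \cite{Nak}, and other choices of $F$ are used to construct $\imath$quantum groups \cite{LuW}.

The main theorem of \cite{Sch} concerns the stratification
$$\cm_0(w)=\bigsqcup_v \cm_0^{reg}(v,w)$$
of the affine quiver variety. It assumes that $Q$ is of Dynkin type and that the quantum Cartan matrix $C_q$ is injective. It states that a functor to a triangulated category $\proj\cp$ separates the strata, and matches the componentwise order on the vectors $v$ with the order of Jensen, Su and Zimmermann \cite{JSZ}. It does not say which $v$ occur, whether the strata are irreducible, whether this order is the inclusion of closures, or how singular the closures are. We answer these questions for every $F$, over an algebraically closed field of any characteristic.

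\subsection{Strata and their closures}
Call $(v,w)$ \emph{dominant} if $w\sigma-C_qv\ge0$. A \emph{rational resolution} is a projective birational map $\pi$ from a smooth variety such that $R\pi_*\co=\co$ and $R^i\pi_*\omega=0$ for $i>0$. In characteristic zero, having one is the same as having rational singularities. Our main result is Theorem~\ref{thm:main}. It applies to all generalized quiver varieties of Dynkin type and to the graded quiver varieties of all acyclic quivers:
\begin{enumerate}
\item the stratum $\cm_0^{reg}(v,w)$ is non-empty if and only if $(v,w)$ is dominant, and it is then irreducible;
\item its closure is the union of the strata with $v'\le v$;
\item this closure is normal and Cohen--Macaulay, and the smooth quiver variety $\cm(v,w)$ is a rational resolution of it.
\end{enumerate}
In characteristic zero, (1) and (2) are known for graded quiver varieties \cite{Nak}, \cite{Qin14}, and irreducibility and normality for classical quiver varieties are due to Crawley-Boevey \cite{CB1}, \cite{CB2}. Statement (3) appears to be new already in the graded case. For cyclic quiver varieties, Qin records the connectedness of $\cm(v,w)$ as an open question \cite[Section 2.2]{Qin16}. We obtain it for all dominant pairs.

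\subsection{Degeneration order}
We show in Theorem~\ref{thm:order} that $Y\le X$ in the order of \cite{JSZ} if and only if $[Y]-[X]$ is a sum of Auslander--Reiten relations. This gives the form of Scherotzke's theorem that holds without assuming $C_q$ injective (Corollary~\ref{cor:order}). For the derived category of $Q$, the corresponding results are due to Keller--Scherotzke \cite{KS} and Contu--Yang \cite{CY}.

\subsection{Orbit closures}
Hernandez and Leclerc realized the orbits of representations of a Dynkin quiver as strata of graded quiver varieties \cite{HL}, see also \cite{CFR}. In types $A$ and $D$, the orbit closures are normal and Cohen--Macaulay by Bobi\'nski and Zwara \cite{BZ1}, \cite{BZ2}. To our knowledge the problem has remained open in type $E$. There the closures were known to be unibranch \cite{Zw1} and regular in codimension two \cite{Zw2}, and L\H{o}rincz and Weyman settled the case of $1$-step representations \cite{LW}. A second problem is the conjecture that rank conditions generate the ideal of an orbit closure. It holds in type $A$ \cite{LM}, \cite{RZ}, and on tangent spaces in type $D$ \cite{BZ3}. We prove the following.
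\begin{itemize}
\item For every Dynkin quiver, all orbit closures are normal and Cohen--Macaulay and have rational resolutions. Their ideals are generated by rank conditions (Theorem~\ref{thm:dynkin}).
\item Orbit closures of modules over standard self-injective algebras of finite representation type are normal and Cohen--Macaulay and have rational resolutions (Theorem~\ref{thm:selfinj}).
\end{itemize}
The second statement extends the cases of nilpotent matrices \cite{KP}, \cite{Do1} and Brauer tree algebras \cite{SZ}. We do not treat arbitrary algebras of finite representation type.

\subsection{The method}
We compute the cohomology of $\cm(v,w)$ from the Koszul complex of the mesh relations. The unstable locus is removed one stratum at a time, by estimating weights in local cohomology. This technique is due to Teleman \cite{Te} and, for singular and derived stacks, to Halpern-Leistner \cite{HaL}. The new point is the choice of the strata. They depend on a slope function, although the stable locus does not. We find a slope function such that the Euler form, which is indefinite in general, is positive on all semistable $\cp$--modules (Proposition~\ref{prop:positive}). In positive characteristic we use good filtrations, in the spirit of \cite{Do1}.

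\section{Nakajima categories and their Euler form}

\subsection{Notations}
Let $k$ be an algebraically closed field. As in \cite{Sch}, paths are composed from left to right and modules are contravariant functors. Thus an arrow $\alpha:y\to x$ acts on a module or representation $X$ by a map $X(\alpha):X(x)\to X(y)$. Modules over Nakajima categories are finite-dimensional, and dimension vectors have finite support. We write $\hom$ for $\dim\Hom$.

\subsection{Nakajima categories}
Let $Q$ be a finite connected acyclic quiver. Throughout, $\Gamma$ is one of the following translation quivers:
\begin{itemize}
\item[(G)] $\Gamma=\Z Q$, the graded case;
\item[(D)] $\Gamma=\Z Q/F$, where $Q$ is of Dynkin type and $F$ is an automorphism of infinite order of the translation quiver $\Z Q$.
\end{itemize}
In case (D), a power of $F$ is a non-zero power of $\tau$. So $F$ acts freely and $\Gamma$ is finite. It may have loops.

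The quiver $\tilde Q$ is obtained by adding a \emph{frozen} vertex $\sigma x$ and arrows $\tau x\to\sigma x\to x$ for each $x\in\Gamma_0$. For $x\in\Gamma_0$, there is a bijection $\alpha\mapsto\bar\alpha$ from the arrows $y\to x$ to the arrows $\tau x\to y$. On arrows of $\Gamma$ we have $\tau\alpha=\bar{\bar\alpha}$. Let $\cR$ be the path category of $\tilde Q$ modulo the relations
$$r_x=\sum_{\alpha:y\to x}\bar\alpha\alpha,\qquad x\in\Gamma_0 .$$
Let $\cS$ be the full subcategory on the frozen vertices, and let $\cp=\cR/\langle\cS\rangle$. For $C\subset\Gamma_0$, the categories $\cR_C$ and $\cS_C$ are the quotients by the frozen vertices outside $\sigma(C)$. Their modules are the modules which vanish at these vertices, so our results cover all configurations $C$.

In case (D), $\cp$ is finite-dimensional by Happel's theorem \cite{Hap}. Hence in both cases all $\cp$--modules are nilpotent, and the simple ones are the modules $S_x$, $x\in\Gamma_0$.

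\subsection{Stability}\label{ss:stability}
Call a representation of $\tilde Q$ \emph{unframed} if it vanishes at all frozen vertices. The unframed $\cR$--modules are the $\cp$--modules. A representation is \emph{stable} if it has no non-zero unframed subrepresentation, \emph{costable} if it has no non-zero unframed quotient, and \emph{bistable} if it is both.

For an $\cR$--module $X$ and $x\in\Gamma_0$, the relation $r_x$ gives a complex
\begin{equation}\label{eq:mesh}
X(x)\xrightarrow{\ a_x\ }\bigoplus_{y\to x}X(y)\xrightarrow{\ b_x\ }X(\tau x).
\end{equation}
By nilpotency, $X$ is stable if and only if all $a_x$ are injective, and costable if and only if all $b_x$ are surjective.

Take the submodule of $X$ generated by the frozen spaces, and divide it by its largest unframed submodule. The result is bistable. It is the intermediate extension $K_{LR}(\res X)$ of \cite[Section 2]{Sch}, and it depends only on the restriction $\res X$ of $X$ to $\cS$.

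We write dimension vectors as $(v,w)$, where $w$ is the frozen part. For functions $a,b$ on $\Gamma_0$, put $\langle a,b\rangle=\sum a(x)b(x)$ and
$$(C_qb)(x)=b(x)-\sum_{y\to x\text{ in }\Gamma}b(y)+b(\tau x),\qquad \chi(a,b)=\langle a,C_qb\rangle .$$
We always write
$$m=w\sigma-C_qv .$$
So $m(x)$ is the dimension of the middle term of \eqref{eq:mesh} minus the dimensions of the outer terms. The pair $(v,w)$ is \emph{dominant} if $m\ge0$. The dimension vector of a bistable module is dominant.

\subsection{The Euler form}
For $\cR$--modules $A$ and $B$, consider the map
$$d:\bigoplus_{\alpha:y\to x\text{ in }\tilde Q}\Hom(A(x),B(y))\longrightarrow\bigoplus_{x\in\Gamma_0}\Hom(A(x),B(\tau x)),$$
$$d(\phi)_x=\sum_{\alpha:y\to x}\big(B(\bar\alpha)\phi_\alpha+\phi_{\bar\alpha}A(\alpha)\big).$$
A linear form on the target is a family of maps $\psi_x:B(\tau x)\to A(x)$. Let $\alpha:y\to x$ with $x\in\Gamma_0$. The coefficient of $\phi_{\bar\alpha}$ in $\sum_z\tr(\psi_zd(\phi)_z)$ is
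\begin{equation}\label{eq:coeff}
c_\alpha(\psi)=A(\alpha)\psi_x+\psi_yB(\tau\alpha),
\end{equation}
where the second term is omitted if $y$ is frozen.

\begin{lemma}\label{lem:psi}
Let $A$ be stable. If all $c_\alpha(\psi)$ vanish on a submodule $B'\subset B$, then $\psi$ vanishes on $B'$. In particular, $d$ is surjective.
\end{lemma}
\begin{proof}
By \eqref{eq:coeff}, the spaces $\psi_x(B'(\tau x))$ form an unframed submodule of $A$.
\end{proof}

Define an automorphism $T$ of the category of $\cp$--modules by $(TB)(x)=B(\tau x)$ and $(TB)(\alpha)=-B(\tau\alpha)$. Let $A$ and $B$ be $\cp$--modules. By \eqref{eq:coeff}, the cokernel of $d$ is dual to $\Hom(TB,A)$. Precede $d$ by the map $f\mapsto(B(\alpha)f_x-f_yA(\alpha))_\alpha$ on $\bigoplus_x\Hom(A(x),B(x))$. This gives a complex, whose Euler characteristic is
\begin{equation}\label{eq:euler}
\chi(A,B)=\hom(A,B)-e(A,B)+\hom(TB,A).
\end{equation}
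Here $\chi$ is evaluated on dimension vectors, and $e(A,B)\ge0$ is the dimension of the middle cohomology. The bijection $\alpha\mapsto\bar\alpha$ shows that
\begin{equation}\label{eq:sym}
\chi(A,B)=\chi(TB,A)=\chi(TA,TB).
\end{equation}

Given $\theta:\Gamma_0\to\mathbb R$, the \emph{slope} of a non-zero dimension vector $u$ is $\langle\theta,u\rangle/\sum_xu(x)$. A non-zero unframed representation is \emph{$\theta$-semistable} if no subrepresentation has larger slope. It is \emph{$\theta$-stable} if all proper non-zero subrepresentations have smaller slope.

\begin{proposition}\label{prop:positive}
There is a function $\theta$ such that $\chi(N,N)>0$ for every $\theta$-semistable $\cp$--module $N$.
\end{proposition}
\begin{proof}
In case (G), choose $\theta$ injective with $\theta(y)>\theta(x)$ for every arrow $y\to x$. Let $y$ be the vertex in the support of $N$ at which $\theta$ is largest. Then $N(y)$ is a submodule, so semistability forces $N$ to be supported at $y$. Thus $\chi(N,N)=(\dim N(y))^2>0$.

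In case (D), the functor $T$ has finite order $n$. Choose $\theta$ constant on $\tau$-orbits, with values on distinct orbits linearly independent over $\mathbb Q$. Then $T$ preserves slopes and $\theta$-stability.

If $f\ne0$ is a $\tau$-invariant function on $\Gamma_0$, then $\chi(f,f)>0$. Indeed, after pulling back to a finite cover $\Z Q/\tau^j$, we may view $f$ as a function on $Q_0$, and $\chi$ becomes a positive multiple of the Cartan form of $Q$. Put $\hat A=\bigoplus_{j=0}^{n-1}T^jA$. If $A$ and $B$ have the same slope, then the dimension vectors of $\hat A$ and $\hat B$ are proportional, by the choice of $\theta$. Therefore
\begin{equation}\label{eq:orbit}
\sum_{j=0}^{n-1}\chi(A,T^jB)=\frac1n\chi(\hat A,\hat B)>0 .
\end{equation}

The module $N$ has a filtration with $\theta$-stable factors of the same slope. A non-zero map between such modules is invertible. By \eqref{eq:euler} and \eqref{eq:orbit}, all the factors lie in a single $T$-orbit. Write this orbit as $A_j=T^jA_0$, $j\in\Z/l$, with the $A_j$ pairwise non-isomorphic, and let $t_j$ be the multiplicity of $A_j$ in $N$. We have
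$$\chi(A_i,A_j)=\delta_{i,j}+\delta_{i,j+1}-e(A_i,A_j),$$
so \eqref{eq:orbit} gives $\sum_je(A_0,A_j)\le1$.

If this sum is zero, then $\chi(N,N)=\sum t_j^2+\sum t_jt_{j+1}>0$. Otherwise there is an $s$ with $e(A_i,A_j)=\delta_{i+s,j}$ for all $i,j$. By \eqref{eq:sym} we have $e(A_{s+1},A_0)=e(A_0,A_s)=1$. Hence $2s+1\equiv0$, and $s$ generates $\Z/l$. Now
$$\chi(N,N)=\frac12\sum_j(t_j-t_{j+s})^2+\sum_jt_jt_{j+1}.$$
If the first sum vanishes, then $t$ is constant and the second sum is positive.
\end{proof}

\section{Generalized quiver varieties and their singularities}

\subsection{The varieties}\label{ss:varieties}
Fix $(v,w)$ and put $V_x=k^{v(x)}$ and $G=\prod_{x}\GL(V_x)$. Let $R$ be the vector space of representations of $\tilde Q$ of dimension $(v,w)$. Let
$$\nu:R\to L=\bigoplus_{x\in\Gamma_0}\Hom(V_x,V_{\tau x}),\qquad X\mapsto(b_xa_x)_x .$$
The scheme $\nu^{-1}(0)$ parametrizes $\cR$--modules. By \cite{Ki}, the stable locus $R^{st}$ is a principal $G$-bundle over a variety which is projective over $\operatorname{Spec}k[R]^G$. We put
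$$\cm(v,w)=(\nu^{-1}(0)\cap R^{st})/G .$$
The differential of $\nu$ at a module $X$ is the map $d$ for $A=B=X$. By Lemma~\ref{lem:psi}, $\nu$ is smooth along $\nu^{-1}(0)\cap R^{st}$, and so $\cm(v,w)$ is smooth.

Let $\cm_0(v,w)$ be the spectrum of the image of $k[R]^G$ in $k[\nu^{-1}(0)]$. In characteristic zero this is the categorical quotient used in \cite{Sch}. In any characteristic, each of its points is the image of an $\cR$--module, and there is a projective map
$$\pi:\cm(v,w)\to\cm_0(v,w).$$

By Donkin's theorem \cite{Do2}, the ring $k[R]^G$ is generated by the matrix entries of paths between frozen vertices and the coefficients of the characteristic polynomials of oriented cycles. So extension by zero gives closed immersions $\cm_0(v',w)\to\cm_0(v,w)$ for $v'\le v$. Their union is $\cm_0(w)$. As $\cp$--modules are nilpotent, $X$ and $K_{LR}(\res X)$ define the same point of $\cm_0(w)$. Hence the map $\res:\cm_0(w)\to\rep(w,\cS)$ is injective on points. The \emph{stratum} $\cm_0^{reg}(v,w)$ is the set of points defined by bistable modules of dimension $(v,w)$. As sets,
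\begin{equation}\label{eq:strata}
\cm_0(v,w)=\bigsqcup_{v'\le v}\cm_0^{reg}(v',w),
\end{equation}
and $\cm_0^{reg}(v,w)$ is open in $\cm_0(v,w)$.

\subsection{The Koszul complex}
Let $K$ be the Koszul complex of $\nu$, with $\co_R\otimes\Lambda^jL^*$ in degree $-j$. It is exact away from $\nu^{-1}(0)$, and on $R^{st}$ it resolves the structure sheaf of $\nu^{-1}(0)$. For $n:\Gamma_0\to\Z$, let
$$\kappa_n=\bigotimes_x(\det V_x^*)^{\otimes n(x)} .$$
This is a character of $G$, and we use the same symbol for the associated line bundle on $\cm(v,w)$. We write $\bH_G$ for equivariant hypercohomology. The next statement is the key step.

\begin{proposition}\label{prop:quant}
If $m+n\ge0$, then the restriction map
$$\bH^*_G(R,K\otimes\kappa_n)\to\bH^*_G(R^{st},K\otimes\kappa_n)=H^*(\cm(v,w),\kappa_n)$$
is bijective.
\end{proposition}
\begin{proof}
Take $\theta$ as in Proposition~\ref{prop:positive}. Order the dimension vectors $0\ne u\le v$ first by slope, then by total dimension, and break the remaining ties arbitrarily. Let $U_u\subset R$ be the open set of representations which have no unframed subrepresentation with dimension vector later than $u$. Let $Z_u\subset U_u$ be the closed set of those which have one with dimension vector $u$. The last $U_u$ is $R$, and removing the sets $Z_u$ in decreasing order leaves $R^{st}$. It therefore suffices to show that the equivariant hypercohomology of $K\otimes\kappa_n$ on $U=U_u$ with supports in $Z=Z_u$ vanishes.

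For $X\in Z$, an unframed subrepresentation $N$ of dimension $u$ has maximal slope, and maximal dimension among those of that slope. So it is unique and $\theta$-semistable, and all non-zero unframed subrepresentations of $X/N$ have smaller slope. In particular $\Hom(N,X/N)=0$. If $Z$ does not meet $\nu^{-1}(0)$, then $K$ is exact near $Z$ and we are done. Otherwise $u$ is the dimension vector of a $\theta$-semistable $\cp$--module, and
\begin{equation}\label{eq:chiu}
\chi(u,u)>0 .
\end{equation}

\emph{The geometry of $Z$.} Write $V=V'\oplus V''$ with $V'$ of dimension $u$. Let $P\subset G$ be the stabilizer of $V'$. Let $\lambda(t)\in G$ act by $t$ on $V'$ and trivially on $V''$. Let $R_+\subset R$ be the subspace on which $V'$ is an unframed subrepresentation, let $R_0$ be the fixed space of $\lambda$, and put $Y=R_+\cap U$ and $Y_0=R_0\cap U$. A point $X\in R_+$ lies in $U$ if and only if $V'$ is $\theta$-semistable and all non-zero unframed subrepresentations of $X/V'$ have smaller slope. This depends only on $V'$ and $X/V'$. So $Y$ is the full preimage of $Y_0$ under the linear projection $p:R_+\to R_0$.

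The map $G\times^PY\to U$ is proper and injective, with image $Z$. It is unramified because $\Hom(N,X/N)=0$. Hence it identifies $G\times^PY$ with $Z$, as a smooth closed subvariety of $U$. The normal bundle $\cn$ fits, on $Y$, into an exact sequence
$$0\to\co_Y\otimes\mathfrak g/\mathfrak p\to\co_Y\otimes R/R_+\to\cn\to0 .$$
Its rank is
$$c=\sum_xu(x)\Big(w(\sigma x)+\sum_{y\to x\text{ in }\Gamma}(v-u)(y)-(v-u)(x)\Big).$$
The only non-zero local cohomology sheaf of $\co_U$ along $Z$ is in degree $c$. It has an exhaustive equivariant filtration with factors $\det\cn\otimes(S^i\cn^*)^*$, $i\ge0$. So it suffices to prove that
$$H^*_G(Z,\ce)=H^*_P(Y,\ce)=0\quad\text{for}\quad\ce=\det\cn\otimes(S^i\cn^*)^*\otimes\Lambda^jL^*\otimes\kappa_n .$$

\emph{The weights.} The cocharacter $\lambda$ acts on $R/R_+$ with weight $-1$, and on $\kappa_n$ with weight $-\langle u,n\rangle$. Its weights on $L^*$ are $0$ and $\pm1$, and the weight $1$ has multiplicity
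$$c'=\sum_xu(x)\,(v-u)(\tau x).$$
We have
$$c-c'=\langle u,w\sigma-C_q(v-u)\rangle=\langle u,m\rangle+\chi(u,u).$$
Hence all weights of $\ce|_{Y_0}$ are at most
$$-c+c'-\langle u,n\rangle=-\chi(u,u)-\langle u,m+n\rangle,$$
which is negative by \eqref{eq:chiu}. The sheaf $p_*\co_Y$ has non-positive weights, and its weight zero part is $\co_{Y_0}$. By the graded Nakayama lemma, $p_*\ce$ has negative weights. So does every $H^q(Y,\ce)$.

Let $P_u$ be the unipotent radical of $P$. The weights of $k[P_u]$ under conjugation by $\lambda$ are non-positive. The Hochschild complex then shows that $H^*(P_u,H^q(Y,\ce))$ has negative weights. As $\lambda$ is central in the Levi factor of $P$, we get $H^*(P,H^q(Y,\ce))=0$ for all $q$. Thus $H^*_P(Y,\ce)=0$.
\end{proof}

\subsection{Good filtrations}
Call a module over a product of general or special linear groups \emph{good} if it has a good filtration. In characteristic zero all modules are good. We use the following facts \cite[II.4]{Ja}, \cite{Do2}. Good modules have no higher cohomology. They are closed under direct summands, tensor products, and restriction to Levi subgroups and derived subgroups. The coordinate ring of the representation space of a quiver is good. In particular, $k[R]\otimes\kappa_n$ and $S^jL^*$ are good $G$-modules.

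\begin{lemma}\label{lem:good}
Let $M$ be a good $G$-module and $j\ge1$. Then $H^i(G,M\otimes\Lambda^jL^*)=0$ for $i\ge j$. If $j\ge2$, then $H^{j-1}(G,M\otimes\Lambda^jL^*)$ is a quotient of the cokernel of the multiplication map
$$(M\otimes L^*\otimes S^{j-1}L^*)^G\to(M\otimes S^jL^*)^G .$$
\end{lemma}
\begin{proof}
There is an exact Koszul sequence
$$0\to M\otimes\Lambda^jL^*\to D^0\to\dots\to D^{j-1}\to0,\qquad D^q=M\otimes\Lambda^{j-1-q}L^*\otimes S^{q+1}L^* .$$
By induction on $j$, we have $H^i(G,D^q)=0$ for $i\ge\max(1,j-1-q)$. Split the sequence into short exact sequences. For $i\ge j-1$, the composite of the connecting maps is a surjection
$$H^{i-j+1}(G,D^{j-1})\to H^i(G,M\otimes\Lambda^jL^*).$$
Its source vanishes for $i\ge j$. For $i=j-1\ge1$, it kills the image of $(D^{j-2})^G$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
In both cases {\rm(G)} and {\rm(D)}, the stratum $\cm_0^{reg}(v,w)$ is non-empty if and only if $(v,w)$ is dominant. If it is, then the following hold.
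\begin{itemize}
\item[a)] The variety $\cm(v,w)$ is connected, and $H^i(\cm(v,w),\kappa_n)=0$ whenever $i>0$ and $m+n\ge0$.
\item[b)] The scheme $\cm_0(v,w)$ is integral, normal and Cohen--Macaulay, and $\pi$ is a rational resolution.
\item[c)] The map $\pi$ is an isomorphism over $\cm_0^{reg}(v,w)$. This stratum is smooth and irreducible, and its closure is $\cm_0(v,w)$. So a non-empty stratum $\cm_0^{reg}(v',w)$ lies in its closure if and only if $v'\le v$.
\end{itemize}
\end{theorem}
\begin{proof}
We saw in \ref{ss:stability} that dominance is necessary. Assume $m\ge0$, and write $\cm$ and $\cm_0$ for the two quiver varieties.

\emph{Cohomology.} Let $m+n\ge0$ and consider the spectral sequence
\begin{equation}\label{eq:ss}
E_1^{-j,i}=H^i(G,k[R]\otimes\kappa_n\otimes\Lambda^jL^*)\Longrightarrow\bH_G^{i-j}(R,K\otimes\kappa_n).
\end{equation}
By Lemma~\ref{lem:good}, the only term of non-negative total degree that can be non-zero is $E_1^{0,0}$. With Proposition~\ref{prop:quant}, this gives the vanishing in a). For $n=0$, consider the maps
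$$k[R]^G\to\bH^0_G(R,K)\to k[\nu^{-1}(0)]^G\to H^0(\cm,\co).$$
The first is surjective by \eqref{eq:ss}, and the composite of the other two is bijective. Therefore
\begin{equation}\label{eq:H0}
k[\cm_0]=\bH^0_G(R,K)=H^0(\cm,\co).
\end{equation}
Since $\nu$ is homogeneous, $k[\cm_0]$ is an $\N$-graded ring with degree zero part $k$. It is non-zero and has no non-trivial idempotents. So $\cm$ is non-empty and connected, hence irreducible. By \eqref{eq:H0}, $\cm_0$ is integral and normal, $\pi$ is surjective and $R\pi_*\co=\co$.

\emph{The general point of $\cm$ is bistable.} Fix $x$ and choose a stable module $X$ at which the rank of $b_x$ is maximal. Suppose that $b_x$ is not surjective. Choose a linear form $f\ne0$ on $X(\tau x)$ with $fb_x=0$. As $m(x)\ge0$, there is a vector $\varepsilon=(\varepsilon_\alpha)$ in $\ker b_x$ which is not in the image of $a_x$.

The rank of $b_x$ is constant near $X$ on the smooth variety $\nu^{-1}(0)\cap R^{st}$. So the linear form $\phi\mapsto\sum_\alpha f\phi_{\bar\alpha}(\varepsilon_\alpha)$ vanishes on the tangent space $\ker d$, and factors through $d$. Thus there is a family $\psi$ such that $c_\alpha(\psi)=\varepsilon_\alpha f$ if $\alpha$ ends in $x$, and $c_\alpha(\psi)=0$ for the arrows ending in other vertices of $\Gamma$.

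Let $X'$ be the kernel of the map $X\to S_{\tau x}$ given by $f$. By Lemma~\ref{lem:psi}, $\psi$ vanishes on $X'$. Choose $\xi$ with $f(\xi)=1$. The images of all arrows lie in $X'$, so \eqref{eq:coeff} gives $\varepsilon_\alpha=X(\alpha)\psi_x(\xi)$. This means $\varepsilon=a_x\psi_x(\xi)$, a contradiction. Hence each $b_x$ is surjective on a dense open subset of $\cm$, and bistable modules exist.

The preimage of $\cm_0^{reg}(v,w)$ is the bistable locus, on which $\pi$ is injective by \ref{ss:varieties}. So $\pi$ is finite over the stratum, and it is an isomorphism there because $\pi_*\co=\co$. Together with \eqref{eq:strata}, this proves c).

\emph{The canonical bundle.} The bundle $\omega_\cm$ is associated with the character $\det R^*\otimes\det L$. Let $h(x)$ be the dimension of the middle term of \eqref{eq:mesh}. The exponent of $\det V_x^*$ is $h(\tau^{-1}x)-h(x)$ in $\det R^*$, and $v(\tau x)-v(\tau^{-1}x)$ in $\det L$. Therefore
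$$\omega_\cm=\kappa_n\quad\text{with}\quad n(x)=m(\tau^{-1}x)-m(x).$$
Here $m+n\ge0$, so $R^i\pi_*\omega_\cm=0$ for $i>0$ by a). By Grothendieck duality, the dualizing complex of $\cm_0$ is a shift of $R\pi_*\omega_\cm$. It is concentrated in one degree, so $\cm_0$ is Cohen--Macaulay.
\end{proof}

\begin{remark}
The Dynkin hypothesis in {\rm(D)} cannot be dropped. If $Q$ is extended Dynkin, $F=\tau$ and $v$ is the minimal imaginary root, then $(v,0)$ is dominant and $\cm(v,0)$ is empty.
\end{remark}

\subsection{Affine quiver varieties and $\cS$--modules}\label{ss:closed}
Let $(v,w)$ be dominant. In case (G) there are no oriented cycles, so Donkin's theorem shows that
$$\res:\cm_0(v,w)\to\rep(w,\cS)$$
is a closed immersion. The same holds in case (D) if $w$ is supported on $\sigma(C)$ and $\cR_C$ is finite-dimensional. Indeed, all cycles then act nilpotently, so the non-leading coefficients of their characteristic polynomials vanish on the reduced scheme $\cm_0(v,w)$. Some hypothesis is needed here: in an example of \cite[Section 3]{Sch}, the image is a cuspidal curve.

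We now find the equations of the image in case (G). Consider first any finite acyclic quiver in which some vertices are frozen. Fix a dimension vector $(v,w)$ and define $R$ and $G$ as before. Call a path of positive length \emph{primitive} if none of its interior vertices is frozen. Attach a generic matrix to each primitive path between frozen vertices, and let $\Omega$ be the polynomial ring in the entries of these matrices.

For a non-frozen vertex $x$, let $\Phi_x$ be the following block matrix over $\Omega$. Its block rows are indexed by the primitive paths $q$ from a frozen vertex to $x$, and its block columns by the primitive paths $p$ from $x$ to a frozen vertex. The block at $(q,p)$ is the matrix of $qp$. Evaluated at a representation, $\Phi_x$ factors through $V_x$. It has rank $v(x)$ if the representation is bistable.

The next lemma is a version of the fundamental theorems of invariant theory. We include a proof valid in all characteristics.

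\begin{lemma}\label{lem:fft}
\begin{itemize}
\item[a)] Let $H$ be trivial, or the special linear group of one frozen space. Then $\Omega^H\to k[R]^{G\times H}$ is surjective.
\item[b)] The kernel of $\Omega\to k[R]^G$ is generated by the minors of size $v(x)+1$ of the matrices $\Phi_x$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on the number of non-frozen vertices. If there are none, then $\Omega=k[R]$. Otherwise choose a non-frozen $x$ such that all arrows starting in $x$ end in frozen vertices. Put $A=\bigoplus_{x\to z}X(z)$ and $E=\bigoplus_{y\to x}X(y)$. Then
$$R=R_1\times\Hom(A,V_x)\times\Hom(V_x,E).$$
Delete $x$ and replace each path of length two through $x$ by an arrow. The new quiver has representation space $R'=R_1\times\Hom(A,E)$. It has the same ring $\Omega$, and the same matrices $\Phi_y$ for $y\ne x$. Let $G'$ be its group.

By \cite{DP}, we have $k[R]^{\GL(V_x)}=k[R']/I$. Here $I=k[R_1]\otimes J$, and $J\subset k[\Hom(A,E)]$ is generated by the minors of size $v(x)+1$. By the straightening law \cite[III.1]{ABW}, $J$ has a filtration whose factors are the products of Schur modules $\nabla_\lambda A\otimes\nabla_\lambda E^*$, for the partitions $\lambda$ with more than $v(x)$ rows. Write $\Lambda^{\lambda'}$ for the tensor product of the exterior powers given by the columns of $\lambda$. The factor for $\lambda$ is the image of the map
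$$\Lambda^{\lambda'}A\otimes\Lambda^{\lambda'}E^*\to J$$
given by products of minors, which induces the canonical surjections $\Lambda^{\lambda'}\to\nabla_\lambda$. In particular $I$ is good for $G'\times H$. So $k[R']^{G'\times H}\to k[R]^{G\times H}$ is surjective, with kernel $I^{G'\times H}$. This proves a).

For b), we must show that $I^{G'}$ is generated by the minors of size $v(x)+1$ of $\Phi_x$. The kernel of $\Lambda^{\lambda'}E^*\to\nabla_\lambda E^*$ is good, since $\lambda$ is the highest weight of the good module $\Lambda^{\lambda'}E^*$. Going through the filtration, we find that $I^{G'}$ is spanned by the images of the spaces $(k[R_1]\otimes\Lambda^{\lambda'}A\otimes\Lambda^{\lambda'}E^*)^{G'}$. Multiply out all columns but the first. Then $I^{G'}$ is spanned by the images of the spaces
$$(k[R']\otimes\Lambda^sE^*)^{G'}\otimes\Lambda^sA,\qquad s>v(x).$$

Let $B$ be the target of $\Phi_x$, so that $\Phi_x$ is the composite $A\to E\to B$. The space $(k[R']\otimes\Lambda^sE^*)^{G'}$ consists of the $G'\times\SL_s$-invariant functions on $R'\times\Hom(k^s,E)$ of degree $s$ in the second factor. Apply a), with $k^s$ as a new frozen space. It shows that these invariants come from the degree $s$ part of $\Omega\otimes k[\Hom(k^s,B)]^{\SL_s}$, which is $\Omega\otimes\Lambda^sB^*$ by \cite{DP}. Pairing with $\Lambda^sA$ gives multiples of the minors of size $s$ of $\Phi_x$.
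\end{proof}

In case (G), we apply this to the finite subquiver of $\tilde Q$ formed by the paths between vertices in the support of $(v,w)$.

\begin{theorem}\label{thm:equations}
In case {\rm(G)}, let $(v,w)$ be dominant. The ideal of $\cm_0(v,w)$ in $k[\rep(w,\cS)]$ is generated by the minors of size $v(x)+1$ of the matrices $\Phi_x$.
\end{theorem}
\begin{proof}
The space $R\times L$ is the representation space of the acyclic quiver obtained by adding an arrow $\rho_x:\tau x\to x$ for each $x$. By Lemma~\ref{lem:fft}, $(k[R]\otimes S^jL^*)^G$ is spanned by products of entries of paths, with $j$ occurrences of the new arrows in total. Singling out one occurrence lifts such a product to $(k[R]\otimes L^*\otimes S^{j-1}L^*)^G$.

By Lemma~\ref{lem:good}, the terms $E_1^{-j,j-1}$ of \eqref{eq:ss} for $n=0$ therefore vanish for $j\ge2$. So \eqref{eq:H0} shows that $k[\cm_0(v,w)]$ is the cokernel of $(k[R]\otimes L^*)^G\to k[R]^G$. The image of this map is generated by the entries of the expressions $q\,r_x\,p$, where $q$ starts and $p$ ends in a frozen vertex. By Lemma~\ref{lem:fft}, these entries and the minors generate the kernel of the surjection $\Omega\to k[\cm_0(v,w)]$. This surjection factors through $k[\rep(w,\cS)]$, where the entries of $q\,r_x\,p$ are already zero.
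\end{proof}

\section{The stratification functor and the degeneration order}

In this section $Q$ is of Dynkin type. Let $\ct=\proj\cp$. This is the bounded derived category $\cd_Q$ in case (G) \cite{Hap}, and the orbit category $\cd_Q/F$ in case (D) \cite{Ke}, \cite[Section 2]{Sch}. It is a triangulated Krull--Schmidt category whose indecomposable objects are the vertices of $\Gamma$. Its Auslander--Reiten triangles are the meshes and its Serre functor is $\Sigma\tau$. In particular, $\ct(?,\Sigma\tau x)$ is the injective hull of $S_x$.

For an object $X$, let $[X]:\Gamma_0\to\N$ record the multiplicities of its indecomposable summands. Following \cite{JSZ}, we write $Y\le X$ if there is a triangle
$$Y\to X\oplus Z\to Z\to\Sigma Y .$$

\begin{lemma}\label{lem:triangle}
Let $A\to B\to Z\xrightarrow{h}\Sigma A$ be a triangle, and let $N$ be the image of $\ct(?,h)$. Then $[A]-[B]+[Z]=C_qu$, where $u(x)=\dim N(\tau^{-1}x)$.
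\end{lemma}
\begin{proof}
After removing split summands of the triangle, we may assume that its first two maps are radical. Then $\ct(?,B)\to\ct(?,Z)\to N\to0$ is a minimal projective presentation, and $N\to\ct(?,\Sigma A)$ is an injective hull.

Consider the complex \eqref{eq:mesh} for $N$. The kernel of $a_x$ is $\Hom(S_x,N)$, which has dimension $[A](\tau x)$. The complex is also obtained by tensoring $N$ with the first three terms of a projective resolution of the simple left module at $\tau x$. So its other two cohomology groups are $\Tor_1$ and $\Tor_0$, of dimensions $[B](\tau x)$ and $[Z](\tau x)$. Its Euler characteristic is $(C_qu)(\tau x)$.
\end{proof}

\begin{theorem}\label{thm:order}
We have $Y\le X$ if and only if $[Y]-[X]=C_qu$ for some dimension vector $u\ge0$. In particular, $\le$ is a partial order, and $Y\oplus W\le X\oplus W$ implies $Y\le X$.
\end{theorem}
\begin{proof}
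The condition is necessary by Lemma~\ref{lem:triangle}. Conversely, suppose that it holds, and define $w$ by $w\sigma=[Y]$. Then $(u,w)$ is dominant. By Theorem~\ref{thm:main}, there is a stable module $M$ of dimension $(u,w)$ over the point $0\in\cm_0(u,w)$.

All paths of positive length between frozen vertices act on $M$ by zero. So the images of the maps $M(\sigma x)\to M(\tau x)$ generate an unframed submodule, and these maps vanish by stability. The non-frozen part of $M$ is therefore a $\cp$--module $N_0$ of dimension $u$. As $a_x$ is injective, $\hom(S_x,N_0)\le[Y](x)$. Hence $N=TN_0$ embeds into $\ct(?,\Sigma Y)$.

Choose a surjection $\ct(?,Z)\to N$. It defines a map $Z\to\Sigma Y$, which we complete to a triangle $Y\to B\to Z\to\Sigma Y$. By Lemma~\ref{lem:triangle}, $[B]=[Y]+[Z]-C_qu=[X]+[Z]$. Thus $B\cong X\oplus Z$.

Transitivity and cancellation are now clear. If $u\ge0$ and $C_qu=0$, then $(u,0)$ is dominant, so there is a stable unframed module of dimension $u$, and $u=0$. This gives antisymmetry.
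\end{proof}

\subsection{Degeneration order on strata}
For a dominant pair, let $\Psi(v,w)$ be the object of $\ct$ with $[\Psi(v,w)]=w\sigma-C_qv$. Up to a fixed autoequivalence, this is the value on $\cm_0^{reg}(v,w)$ of the stratification functors of \cite[Section 4]{Sch}.

\begin{corollary}\label{cor:order}
Let $(v',w)$ be dominant.
\begin{itemize}
\item[a)] The map $\Psi$ sends the set of strata whose closure contains $\cm_0^{reg}(v',w)$ onto the set of isomorphism classes of objects $X$ with $\Psi(v',w)\le X$.
\item[b)] The map $\Psi$ separates the strata of $\cm_0(w)$ for every $w$ if and only if $C_q$ is injective. In that case it is an isomorphism of posets from the strata, ordered by inclusion of closures, onto $\{X\mid\Psi(0,w)\le X\}$.
\end{itemize}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, the strata in a) are given by the dominant pairs $(v'+u,w)$ with $u\ge0$. Their images have classes $[\Psi(v',w)]-C_qu$, so a) follows from Theorem~\ref{thm:order}. If $C_q$ is injective, then b) follows from a). Otherwise there are distinct $v_1,v_2\ge0$ with $C_qv_1=C_qv_2$. For suitable $w$ both pairs $(v_i,w)$ are dominant, and give two strata with the same image.
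\end{proof}

\section{Orbit closures}

Let $M$ be a representation of a quiver $Q$ with dimension vector $d$, and let $\co_M\subset\rep(Q,d)$ be its orbit under base change. Every block matrix $\Theta$ of linear combinations of paths can be evaluated on $\rep(Q,d)$. The \emph{rank scheme} of $M$ is defined by the minors of size $\operatorname{rank}\Theta(M)+1$ of all such $\Theta$ \cite{RZ}. It contains $\overline{\co_M}$ as a closed subscheme. For Dynkin quivers, equality is the conjecture recorded in \cite{BZ3}.

\begin{theorem}\label{thm:dynkin}
Let $M$ be a representation of a Dynkin quiver. Then $\overline{\co_M}$ is normal and Cohen--Macaulay and has a rational resolution. It coincides with the rank scheme of $M$.
\end{theorem}
\begin{proof}
We first recover, over any $k$, the identification of orbits with strata from \cite{HL}. Take $\Gamma=\Z Q$, and identify $\ct$ with the derived category of representations of $Q$. Let $C$ be the set of vertices $s_i$ given by the simple representations. Let $w(\sigma s_i)=d_i$, and let $w$ vanish elsewhere.

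Consider the morphisms
$$\sigma s_i\to s_i\xrightarrow{\ g\ }\tau s_j\to\sigma s_j,$$
where $g$ runs through a set of paths giving a basis of $\cp(s_i,\tau s_j)$. Any path of positive length from $\sigma s_i$ to $\sigma s_j$ is a linear combination of these, modulo products of shorter paths between frozen vertices. So they generate $\cS_C$. By Serre duality, $\cp(s_i,\tau s_j)$ is dual to $\Ext^1(s_j,s_i)$, whose dimension is the number of arrows $j\to i$ in $Q$. Hence $\rep(w,\cS)$ is a closed subscheme of $\rep(Q,d)$. The strata of $\cm_0(w)$ become disjoint subsets of $\rep(Q,d)$ which are stable under base change.

Let $M'\in\rep(Q,d)$. Applying Lemma~\ref{lem:triangle} along a composition series of $M'$, we find $v\ge0$ with $w\sigma-C_qv=[M']$. This pair is dominant, so its stratum is non-empty by Theorem~\ref{thm:main}. Non-isomorphic representations give different vectors $v$. Thus there are at least as many non-empty strata as orbits, and the number of orbits is finite by Gabriel's theorem. It follows that the non-empty strata are exactly the orbits. In particular $\rep(w,\cS)=\rep(Q,d)$.

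By \ref{ss:closed}, we have $\overline{\co_M}=\cm_0(v,w)$ for a dominant pair $(v,w)$, and the first assertion follows from Theorem~\ref{thm:main}. The blocks of $\Phi_x$ are linear combinations of paths of $Q$, and $\Phi_x(M)$ has rank $v(x)$. So the generators given in Theorem~\ref{thm:equations} are among the equations of the rank scheme. This proves the second assertion.
\end{proof}

Finally, we give an application of case (D). Recall that an algebra of finite representation type is \emph{standard} if its category of indecomposable modules is the mesh category of its Auslander--Reiten quiver.

\begin{theorem}\label{thm:selfinj}
Let $A$ be a basic standard self-injective algebra of finite representation type. Then every orbit closure in $\rep(w,A)$ is normal and Cohen--Macaulay and has a rational resolution.
\end{theorem}
\begin{proof}
We may assume that $A$ is connected and not simple. By Riedtmann's theorem \cite{Ri}, the stable Auslander--Reiten quiver of $A$ is $\Z Q/F$ with $Q$ of Dynkin type. Let $C$ consist of the modules $P/\operatorname{soc}P$ with $P$ indecomposable projective. As $A$ is standard, $\cR_C$ is the category of indecomposable $A$-modules, and the frozen vertices are the projectives. So $\cR_C$ is finite-dimensional, and $\cS_C$--modules are $A$-modules.

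For an $A$-module $M$, let $X(U)$ be the space of maps $U\to M$ which factor through a projective. The $\cR_C$--module $X$ is bistable and restricts to $M$. If $U\to I$ is an injective hull, then
$$\dim X(U)=\hom(I,M)-\hom(I/U,M).$$
The map $U\mapsto I/U$ permutes the non-projective indecomposable modules. Hence the dimension vector of $X$ determines $\hom(U,M)$ for all $U$. By a theorem of Auslander \cite{Au}, it determines $M$ up to isomorphism. So the orbits are the strata, and the claim follows from Theorem~\ref{thm:main} and \ref{ss:closed}.
\end{proof}

\end{document}
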